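# The quasi-symmetry conjecture fails in every dimension $n\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension $n\ge3$ we construct a smooth metric with a sequence of Laplace eigenfunctions that are positive outside sets of volume $\lambda^{-\delta}$. This disproves the quasi-symmetry conjecture. The same eigenfunctions have nodal volume at least $\lambda^{1+\delta}$, and doubling index at least $\lambda^{\delta}$ on most balls of wavelength size. On the sphere, the metric can be arbitrarily close to the round one.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian $n$-manifold, and let $u$ be a real eigenfunction, $\Delta u+\lambda^2u=0$ with $\lambda>0$. Its doubling index in a ball $B$ is $\mathcal N_u(B)=\log_2(\sup_{2B}|u|/\sup_B|u|)$. For real-analytic $g$, Donnelly and Fefferman [DF] proved three facts.

- **(A)** $c\le \operatorname{vol}\{u>0\}/\operatorname{vol}\{u<0\}\le C$.
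- **(B)** $c\lambda\le\mathcal H^{n-1}\{u=0\}\le C\lambda$.
- **(C)** The doubling index is bounded on most balls of radius comparable to $1/\lambda$.

For smooth metrics, (A) is the *quasi-symmetry conjecture* and (B) is Yau's conjecture. Statement (C) implies (A), and on surfaces it is the weak form of a conjecture of Nazarov, Polterovich and Sodin [NPS]. See [LM, §1 and §3.5].

**Previous results.** For smooth metrics, Logunov [L1, L2] proved the lower bound in (B) and a polynomial upper bound.

Logunov, Lakshmi Priya and Sartori [LPS] considered a Euclidean harmonic function that vanishes at the centre of a unit ball and has doubling index $N$. They bounded its nodal volume below by $c_\varepsilon N^{1-\varepsilon}$. Their guiding conjecture was that the average doubling index drops in proportion to the scale. Wang [W] removed the $\varepsilon$. He also showed that the positivity set has volume at least $c(\log(1+N))^{1-n}$, extending a planar theorem of [NPS].

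Two recent preprints of OpenAI treat the upper bound in (B). The first [O1] proves it on smooth surfaces, which implies (A) for $n=2$ by [LM, §3.5]. The second [O2] gives smooth counterexamples to it in dimensions three and four. Excess nodal volume does not by itself contradict (A). To my knowledge (A) has remained open for $n\ge3$, with only polynomial bounds available, such as
$$\operatorname{vol}\{u<0\}\ge c\lambda^{-(n-1)/2}.\tag{1.1}$$
This follows from $\int u=0$ and the estimate $\|u\|_1\ge c\lambda^{-(n-1)/4}\|u\|_2$ of [SZ].

**New results.**

**Theorem 1.** For each $n\ge3$ there is $\delta>0$ with the following property. Every closed connected smooth $n$-manifold $M$ carries a $C^\infty$ metric $g$ with eigenfunctions $u_j$, $\lambda_j\to\infty$, such that:

1. $\operatorname{vol}\{u_j\le0\}\le\lambda_j^{-\delta}$.
2. $\mathcal H^{n-1}\{u_j=0\}\ge\lambda_j^{1+\delta}$.
3. For each fixed $R>0$ and all large $j$, we have $\mathcal N_{u_j}(B(x,R/\lambda_j))\ge\lambda_j^{\delta}$ for all $x$ outside a set of volume at most $\lambda_j^{-\delta}$.

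The eigenvalues $\lambda_j^2$ are simple and the nodal sets are smooth. On $S^n$, the metric can be chosen in any $C^\infty$ neighbourhood of the round metric.

In fact every sign pattern occurs.

**Theorem 2.** The metric in Theorem 1 can be chosen so that, for every measurable $E\subset M$, some sequence of eigenfunctions $w_j$ satisfies $\operatorname{vol}(\{w_j>0\}\,\triangle\,E)\to0$.

By (1.1) and [L1], parts 1 and 2 are optimal up to the value of $\delta$. By [O1], the restriction $n\ge3$ is necessary.

The harmonic functions $e^{\lambda_js}u_j(x)$ on $M\times\mathbb R$ have doubling index comparable to $\lambda_j$ on balls of any fixed small radius [DF]. So the Riemannian analogues of the averaging law proposed in [LPS], and of the logarithmic bound in [W], also fail by a power of $N$.

**Method and credit.** We build a function $v$ and an approximate eigenfunction of size about $e^{\lambda v}$, and then absorb the error into the metric.

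The main new ingredient is the multiscale construction of $v$ in §3. First, repeated corrugation raises the local frequency $\lambda|\nabla v|$ above $\lambda$ by a power of $\lambda$. Then, below the wavelength, we repeatedly create pits in the graph of $v$ and flood them. The resulting *lakes* support positive solutions and fill almost all of $M$.

I have not been able to consult the texts of [O1, O2], and the proofs use no result from them. As I recall it, the outer scheme of §§4–5 (random superposition of local waves, correction of the metric, passage to one limiting metric) is that of [O2], as is the idea of corrugating an amplitude. I also recall a companion preprint with a power-law violation of (B) in dimension five. I therefore claim part 2 as new only in that a power law holds in dimensions three and four, and on every manifold. The local waves go back to Hörmander [H].

Besides textbook facts, we use one theorem, and only for part 2.

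**Theorem L** (Logunov [L2]). Let $Y$ be a compact subset of a smooth Riemannian $k$-manifold. There are $c,\rho_0>0$ such that every harmonic function $h$ on $B(y,\rho)$, with $y\in Y$, $\rho<\rho_0$ and $h(y)=0$, satisfies $\mathcal H^{k-1}(\{h=0\}\cap B(y,\rho))\ge c\rho^{k-1}$.

## 2. The background metric

Where $\nabla f\neq0$, define
$$S[f]=S_g[f]=\max_{|e|=1,\ e\perp\nabla f}\nabla^2f(e,e)+\frac{\nabla^2f(\nabla f,\nabla f)}{1+|\nabla f|^2}.$$
Positivity of $S[f]$ will allow a localized wave to touch $e^{\lambda f}$ from below.

Write points of $S^n\subset\mathbb C\times\mathbb R^{n-1}$ as $(z,x')$. Let $\Gamma=\{x'=0\}$ and let $d$ be the round distance to $\Gamma$, so that $z=e^{i\theta}\cos d$. If $M\ne S^n$, embed the solid torus $\{d\le3/2\}$ in $M$ and put $d=3/2$ outside it.

Suppose the metric is $\omega(d)^2$ times the round one and $f=f(d)$. Taking $e$ parallel to $\partial_\theta$ gives
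$$S[f]\ge\frac{f'}{2\omega^2}\Big(\log\big[(\omega^2+f'^2)\cos^2d\big]\Big)'.\tag{2.1}$$

**Lemma 2.1.** There are $v_\pm\in C^\infty(M)$ and a metric $g$ such that, with $M_\pm=\{v_\pm\ge v_\mp\}$:

(a) Near $\Gamma$, $v_+=v_-$ is a function of $d$ of the form $-\beta d^2+O(d^4)$, with $0<\beta\le1/8$. Also, $v_\pm$ has no critical point on $M_\pm\setminus\Gamma$.

(b) The metric $g$ is round near $\Gamma$, and $S_g[v_\pm]>0$ on $M_\pm\setminus\Gamma$.

If $M=S^n$, we may take $g$ round.

*Proof.* **The sphere.** Put $\psi_\pm=|z|^2-1\pm\kappa\chi(|z|)\operatorname{Re}z$ and $v_\pm=\beta\psi_\pm$. Here $\chi\ge0$ equals $1$ near $0$ and has small support, and $\kappa>0$ is then taken small.

Near $\{z=0\}$ we have $\pm\partial\psi_\pm/\partial(\operatorname{Re}z)\ge\kappa$ on $M_\pm$. Elsewhere off $\Gamma$ there are no critical points for small $\kappa$. This gives (a).

On the support of $\chi$, the Hessian of $\psi_\pm$ is at least $1$ on some $2$-plane. That plane contains a unit vector orthogonal to the gradient. Off the support, $\nabla^2\psi_\pm(e,e)=2\sin^2d$ for the unit vector $e$ parallel to $\partial_\theta$. Hence $S[v_\pm]\ge(c\beta-C\beta^3)d^2$, which gives (b) for small $\beta$.

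**General $M$.** Let $g_0$ be a metric that is round on $\{d\le1\}$. The manifold $\{d\ge1\}$ is connected and has nonempty boundary. So $-d^2$ extends from $\{d\le1\}$ to a smooth function $\psi$ whose critical points off $\Gamma$ are nondegenerate and are not local maxima [M, §8].

Near each such point take Morse coordinates with $\psi=\text{const}+x_1^2\pm\cdots$, and put $\psi_\pm=\psi\pm\kappa\chi x_1$ with a cutoff $\chi$ and small $\kappa$. Elsewhere put $\psi_\pm=\psi$. As before, the functions
$$v_\pm=\beta L^{-1}(e^{L\psi_\pm}-1)$$
satisfy (a).

Choose $L\ge2$ so large that, on $M_\pm\cap\{d\ge1\}$ and in the metric $g_0$,
$$\nabla^2v_\pm(e,e)+s\,\nabla^2v_\pm(\nu,\nu)>0\qquad(s\ge\tfrac12),$$
where $\nu$ is the unit gradient and $e\perp\nu$ is any unit vector. This choice does not depend on $\beta$.

Let $g=\omega(d)^2g_0$, where $\omega$ is nonincreasing, equals $1$ for $d\le1/2$, and equals a constant $\omega_0>0$ for $d\ge1$. The right side of (2.1) is positive on $0<d\le1/2$ if $\beta$ is small. It is positive on $1/2\le d\le1$ because $v_\pm'<0$ and both $\omega$ and $|v_\pm'|$ are nonincreasing there. Finally, for small $\omega_0$ we have $|\nabla v_\pm|_g\ge1$ on $M_\pm\cap\{d\ge1\}$, so $S_g[v_\pm]>0$ there too. ∎

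Fix $v_\pm$, and let $\mathcal G$ be the set of all smooth metrics satisfying (b). For $g\in\mathcal G$, compactness and (2.1) give
$$|\nabla v_\pm|\ge cd,\qquad S_g[v_\pm]\ge cd^2\tag{2.2}$$
off $\Gamma$ in a neighbourhood of $M_\pm$.

Suppose $g'$ is round near $\Gamma$ and $\|g'-g\|_{C^2}\le s$. Then $|g'-g|\le Csd^2$ and $|\nabla(g'-g)|\le Csd$. Since $|\nabla v_\pm|\le Cd$, the quantity $S[v_\pm]$ changes by $O(sd^2)$. Therefore:

> **(2.3)** A metric that is round near $\Gamma$ and sufficiently $C^2$-close to a given $g\in\mathcal G$ belongs to $\mathcal G$.

## 3. Construction of the amplitude

Fix $g\in\mathcal G$. Let $\lambda^2=m(m+n-1)$, where $m$ is a large integer. Put $d_0=\lambda^{-\alpha}$, with a small $\alpha=\alpha(n)>0$ to be fixed in §3.3.

Cover $M$ by finitely many closed coordinate cubes, lying inside charts in which
$$\tfrac12\le(g_{ij})\le2,\qquad|\partial g_{ij}|\le\ell^{-1},\qquad|\partial^2g_{ij}|\le\ell^{-2}$$
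for some $\ell=\ell(g)\in(0,1]$. We write $\partial$ for coordinate derivatives and $|Q|$ for coordinate volume.

### 3.1. Cells

A *cell* consists of a closed set $Q$, its double $2Q$, and a smooth function $f$ on $2Q$. There are three kinds.

- The **core** has $Q=\{d\le2d_0\}$, $2Q=\{d\le4d_0\}$ and $f=\frac m\lambda\log\cos d+d_0^2$.
- A **lake** has $Q=\{|x-x_0|_{g(x_0)}\le r\}$ in a chart, and $f$ constant.
- A **patch** has a coordinate cube $Q$ of side $r$, a function $f$ without critical points, and a parameter $\eta$ with $r/\ell\le\eta\le\eta_0$. Here $\eta_0=\eta_0(n)$ is small. Define $G$ and $\tau$ by
$$G^{-1}=|Q|^{-1}\int_Q|\nabla f|^{-1}dx,\qquad\tau=\lambda Gr.$$
We require that on $2Q$
$$|\partial^2f|\le G\,\frac\eta r,\qquad|\partial^3f|\le G\Big(\frac\eta r\Big)^2,\qquad S[f]\ge\eta^{1/10}\,G\,\frac\eta r.\tag{3.1}$$

A finite family of cells whose sets $Q$ cover $M$ has the *envelope*
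$$v(x)=\max\{f(x):\ (Q,f)\text{ in the family},\ x\in Q\}.$$
The sets $Q$ may overlap. The family is *coherent* if
$$\begin{aligned}f&\le v&&\text{on }2Q,\text{ for every cell},\\ f&\le v-\lambda^{-1}\log^2\lambda&&\text{on }2Q\setminus Q,\text{ for the core and every lake}.\end{aligned}\tag{3.2}$$

A *refinement* of a patch $(Q,f,\eta)$ is a finite family of cells whose sets have union $Q$, whose doubles lie in $2Q$, and which has the following property. Let $\tilde f$ be their envelope on $Q$, extended by $f$ on $2Q\setminus Q$. Then $\tilde f\ge f$, and the new cells satisfy (3.2) with $\tilde f$ in place of $v$.

Replacing a patch by a refinement preserves coherence. Indeed, the new envelope dominates both the old envelope and $\tilde f$.

The patches in a refinement are called *children*, and their data carry primes. For a quantity $Y'$ defined on the children, put
$$\mathbb E\,Y'=\sum_{\text{children}}\frac{|Q'|}{|Q|}\,Y'.$$

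**Normalization.** Let $x_0$ be the centre of a patch and let $I=[-\frac12,\frac12]^n$. Put
$$F(y)=\frac{f(x_0+ry)-f(x_0)}{Gr},\qquad y\in2I,$$
and use the metric $\hat g_{ij}(y)=g_{ij}(x_0+ry)$. Its first and second derivatives are $O(\eta)$ and $O(\eta^2)$. Let $\hat S$ be defined like $S$, using $\hat g$ and the denominator $G^{-2}+|\nabla F|^2$. Then (3.1) reads
$$|\partial^2F|\le\eta,\qquad|\partial^3F|\le\eta^2,\qquad\hat S[F]\ge\eta^{11/10}.$$
In particular $|\nabla F|=1+O(\eta)$ on $2I$.

The following criterion is immediate from (3.1).

> **(∗)** Let $I'\subset I$ be a cube of side $\rho$. Let $\tilde F$ be smooth without critical points on $2I'$, and let $\mu$ be the harmonic mean of $|\nabla\tilde F|$ on $I'$. Suppose that on $2I'$
> $$|\partial^2\tilde F|\le\mu K,\qquad|\partial^3\tilde F|\le\mu K^2,\qquad\hat S[\tilde F]\ge\sigma\mu K,$$
> where $K\ge1$, $\sigma>0$ and $K\rho\le\min(\eta_0,\sigma^{10})$. Then $(I',\tilde F)$ defines a patch with $r'=\rho r$, $G'=\mu G$ and $\eta'=K\rho$.

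### 3.2. Two refinements

In this subsection $c,C$ depend only on $n$. Put $\gamma=1/240$.

**Lemma 3.1 (corrugation).** If $\eta_0$ is small enough, every patch has a refinement by patches whose cubes tile $Q$, such that:

(a) $\frac12\le G'/G\le2$ and $\tau'\le\tau/2$, and each of $r'/r$, $\tau'/\tau$, $\eta'$ is at least $\eta^{32}$.

(b) $\mathbb E[G/G']\le1-c\eta^{3/2}$.

(c) $\mathbb E[\eta'^{-\gamma}]\le C\eta^{-7\gamma/8}$.

*Proof.* Let $p_0=\nabla F(0)$, and let $e_0$ attain the maximum in $\hat S[F](0)$. Since $n\ge3$, there is a linear form $\omega$, of unit length for $\hat g(0)$, with $\omega(p_0)=\omega(e_0)=0$. We corrugate in this third direction.

Put $b=\eta^{1/8}$. Choose a smooth $1$-periodic $\phi$ with $0\le\phi\le1$ such that
$$\phi(s)=s^2/2\quad(|s|\le\tfrac12-b),\qquad|\phi^{(j)}|\le Cb^{1-j}\quad(j=1,2,3).$$
Choose $0\le\chi\le1$ supported in the interior of $I$, equal to $1$ at distance at least $b$ from $\partial I$, with $|\partial^j\chi|\le Cb^{-j}$ for $j\le 3$. Set
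$$\tilde F=F+w,\qquad w=\eta^{7/4}\chi(y)\,\phi(\omega(y)/\eta)\ge0.$$
Then $|\partial^3w|\le C\eta^{-3/2}$, and
$$\begin{aligned}\partial w&=\eta^{3/4}\chi\phi'\,\omega+O(\eta^{13/8}),\\ \nabla^2w&=\eta^{-1/4}\chi\phi''\,\omega\otimes\omega+\eta^{3/4}\phi'\,(\omega\otimes\partial\chi+\partial\chi\otimes\omega)+O(\eta^{3/2}).\end{aligned}$$
The second formula also holds for $\partial^2w$.

*Positivity of $\hat S$.* At $y\in2I$, the vector $p=\nabla\tilde F(y)$ equals $p_0+O(\eta^{3/4})$. Hence $\omega(p)=O(\eta^{3/4})$, and
$$\nabla^2w(p,p)=O(\eta^{9/8}+\eta^{11/8}+\eta^{3/2}).$$
The span of $e_0$ and $p_0$ contains a unit vector $e\perp p$ with $e=e_0+O(\eta^{3/4})$. Since $\omega(e)=0$, we have $\nabla^2w(e,e)=O(\eta^{3/2})$. Moreover $\nabla^2F(y)=\nabla^2F(0)+O(\eta^2)$ and $\nabla^2F(0)=O(\eta)$. Therefore
$$\hat S[\tilde F](y)\ge\hat S[F](0)-C\eta^{9/8}\ge\tfrac12\eta^{11/10}.\tag{3.3}$$

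*The children.* Tile $I$ by equal dyadic cubes whose side $\rho$ satisfies
$$\tfrac12\min(\eta^{7/8},\eta_0)<K\rho\le\min(\eta^{7/8},\eta_0),\qquad K=C_1\eta^{-1/4},$$
where $C_1$ is a large dimensional constant. Call a cube *good* if, on its double, $\chi=1$ and $\operatorname{dist}(\omega/\eta,\mathbb Z)\le\frac12-b$. Since $\rho\le\eta b$, the other cubes have total volume at most $Cb$.

On the double of a good cube, $\partial^2w=\eta^{-1/4}\omega\otimes\omega$ and $\partial^3w=0$. Take for $e$ the normalized projection onto $p^\perp$ of the vector dual to $\omega$. This gives $\hat S[\tilde F]\ge\frac12\eta^{-1/4}$. So (∗) applies with $\sigma=1/(4C_1)$, provided $\eta_0\le\sigma^{10}$.

Subdivide the other cubes to a side in $(\frac12\eta^{31},\eta^{31}]$. By (3.3), criterion (∗) applies to them with $K=\eta^{-1}$ and $\sigma=\eta^3$. It gives $\eta'\ge\frac12\eta^{30}$.

Since $w\ge0$ and $w$ is supported in $I$, we have obtained a refinement. Part (a) is clear. Part (c) follows from
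$$\mathbb E[\eta'^{-\gamma}]\le C\eta^{-7\gamma/8}+C\eta^{1/8-30\gamma},\qquad 30\gamma=\tfrac18.$$

*Growth of the gradient.* Since $\omega(\nabla F)=O(\eta)$ on $I$,
$$|\nabla\tilde F|^2=|\nabla F|^2+\eta^{3/2}\chi^2\phi'^2+O(\eta^{13/8}).$$
Also $\int_I|\nabla F|^{-1}=1$ and $\int_I\chi^2\phi'^2\ge c$. Hence $\mathbb E[G/G']=\int_I|\nabla\tilde F|^{-1}\le1-c\eta^{3/2}$. ∎

**Lemma 3.2 (flooding).** For each $\eta_1\in(0,\eta_0]$ there is $c_1=c_1(n,\eta_1)>0$ such that the following holds for large $\lambda$. Every patch with
$$\eta\ge\eta_1,\qquad r\le1/\lambda,\qquad\tau\ge\log^3\lambda$$
has a refinement consisting of one lake, of radius between $c_1r$ and $r$, and of patches satisfying
$$\mathbb E[1]\le1-c_1,\qquad c_1\le G'/G\le c_1^{-1},\qquad r'/r\ge c_1,\qquad\eta'\ge c_1,\qquad\tau'\le\tau/2.$$

*Proof.* In this proof, lengths, gradients and traces refer to the constant metric $\hat g(0)$. Let $T[F]$ be the largest trace of $\partial^2F$ on a $2$-plane containing $\nabla F$.

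As $\lambda\to\infty$ we have $r\to0$ and $G\to\infty$. So $\hat S-T\to0$, uniformly on functions with bounded $C^2$ norm and gradient bounded below. In particular $T[F]\ge\sigma_1:=\frac12\eta_1^{11/10}$.

Choose a unit linear form $\omega$ with $\omega(\nabla F(0))=0$. Fix a cutoff $0\le\chi\le1$ supported in the interior of $I$ and equal to $1$ on $\frac12I$. For a small $\kappa=\kappa(n,\eta_1)>0$ put
$$F_\pm=F+\chi\cdot\big(\pm\kappa\,\omega(y)+\kappa^2|y|^{1/2}\big),\qquad\tilde F=\max(F_+,F_-)\ge F.$$
The square root creates a pit. The crease along $\omega=0$ removes the saddle point on its rim.

The Hessian of $|y|^{1/2}$ has eigenvalues $|y|^{-3/2}(-\frac14,\frac12,\dots,\frac12)$. Its trace on *every* $2$-plane is therefore at least $\frac14|y|^{-3/2}$. We use this in two regions.

- If $|y|\ge\kappa^2$, then $\nabla F_\pm=\nabla F+O(\kappa)$. Hence $T[F_\pm]\ge\sigma_1-C\kappa\ge\sigma_1/2$.
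- If $0<|y|\le\kappa^2$, the trace of $\partial^2F_\pm$ on every $2$-plane is at least $\frac1{4\kappa}-C\ge1$. In this region the derivative in the direction dual to $\omega$ satisfies
$$\pm\partial_\omega F_\pm\ge\kappa-C\kappa^2\pm\tfrac12\kappa^2\omega(y)|y|^{-3/2}.\tag{3.4}$$

Let $R=\kappa^6$. On $|y|\le R$ we have $\tilde F=\kappa^2|y|^{1/2}+O(\kappa^6)$. Thus
$$\tilde F<0.5\,\kappa^5\quad(|y|\le R/8),\qquad\tilde F\ge0.6\,\kappa^5\quad(R/2\le|y|\le R).\tag{3.5}$$
Take the lake $\{|y|\le R/2\}$ with the constant value $0.5\,\kappa^5$.

Tile $I$ by cubes of a small side $\rho=\rho(n,\eta_1)$, and discard those contained in $\{|y|\le R/8\}$. For each remaining cube $I'$, and each sign for which $I'$ meets $\{\pm\omega\ge0\}$, take the child $(I',F_\pm)$.

On $2I'$ we have $|y|\ge R/16$ and $\pm\omega\ge-C\rho$. So for small $\rho$, the estimates in the two regions give $|\nabla F_\pm|\ge\kappa/2$ on $2I'$. The $C^3$ norm of $F_\pm$ there is bounded in terms of $\kappa$, and $\hat S[F_\pm]\ge\sigma_1/4$ for large $\lambda$. Hence (∗) applies for small $\rho$, with $K$, $\sigma$ and two-sided bounds for $\mu$ that do not depend on $\rho$. For small $\rho$ we also get $\tau'\le\tau/2$.

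By (3.5), the new envelope is at least $\tilde F$. In the original units, the margin around the lake is at least $0.1\,\kappa^5Gr\ge\lambda^{-1}\log^2\lambda$. So this is a refinement.

The discarded cubes have total volume at least $cR^n$. The cubes used twice have total volume at most $C\rho$. Hence $\mathbb E[1]\le1-cR^n/2$ for small $\rho$. ∎

The next lemma shows that the occasional deterioration of $\eta$ does not cancel the gains.

**Lemma 3.3.** There are $\eta_1\in(0,\eta_0]$ and $b,t\in(0,\frac1{100}]$, depending only on $n$, such that the weights
$$W_1=G^{-1}r^{-t}(1+b\eta^{-\gamma}),\qquad W_2=\tau^{-t}(1+b\eta^{-\gamma})$$
have the following properties.

(a) $\mathbb EW_1'\le W_1$ for every corrugation.

(b) $\mathbb EW_2'\le W_2$ for every flooding, and for every corrugation with $\eta<\eta_1$.

(c) $\mathbb E[\eta'^{-\gamma}]\le\eta^{-\gamma}+C$ for both operations.

*Proof.* By Lemma 3.1(c), we can choose $\eta_1$ so that $\mathbb E[\eta'^{-\gamma}]\le\frac14\eta^{-15\gamma/16}$ for corrugations with $\eta<\eta_1$. For these, Lemma 3.1(a),(b) give
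$$\frac{\mathbb EW_i'}{W_i}\le\frac{\eta^{-32t}\big(1+\frac b2\eta^{-15\gamma/16}\big)}{1+b\eta^{-\gamma}},\qquad i=1,2.$$
Suppose $32t\le\gamma b/2$. Then $\eta^{-32t}\le(\eta^{-\gamma})^{b/2}\le1+\frac b2\eta^{-\gamma}$, and also $\eta^{-32t}\le\eta^{-\gamma/16}$. So the ratio is at most $1$.

If $\eta\ge\eta_1$, then $r/r'$, $\tau/\tau'$ and $1/\eta'$ are bounded by a constant for both operations. Moreover $\mathbb E[G/G']\le1-c$ for a corrugation, and $\mathbb E[1]\le1-c$ for a flooding. The ratios in (a) and (b) are therefore at most $(1-c)C^t(1+Cb)$. Choose $b$ small, and then $t$ small.

Part (c) follows from the same two cases. ∎

### 3.3. Iteration

Put $\varepsilon=t^2/1000$ and $\alpha=\gamma\varepsilon/4$. From now on $c,C$ may depend on $g$. The letter $B$ denotes exponents depending only on $n$, which may increase from line to line.

**Proposition 3.4.** For large $\lambda$ there is a coherent family, consisting of the core, lakes and patches, with the following properties.

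(a) The union $X$ of the doubles of the core and the patches has volume at most $\lambda^{-\alpha}$.

(b) Every patch has $\eta\ge\lambda^{-32\varepsilon}$, $\ \lambda^{-2\varepsilon}\le G\le\lambda^B$, $\ \tau\ge\lambda^{t/5}$ and $r\ge\lambda^{-B}$.

(c) Every lake has radius between $\lambda^{-B}$ and $\lambda^{-1-t/4}$.

(d) The doubles of the lakes and patches lie in $\{d>d_0/2\}$.

(e) The envelope $v$ is $\lambda^B$-Lipschitz.

*Proof.* **The initial family.** Subdivide the covering cubes into cubes of side $r\in[\frac12d_0^{52},d_0^{52}]$. For each sign, take those that meet $M_\pm\cap\{d\ge d_0\}$, with the function $v_\pm$ and $\eta=r/d_0^2$. By (2.2), on their doubles $cd_0\le|\nabla v_\pm|\le C$ and $S[v_\pm]\ge cd_0^2$. Since $\eta^{1/10}G\eta/r\le Cd_0^3$, they are patches.

Add the core. For $d\le4d_0$, its function $f$ satisfies
$$v_\pm-f=(\tfrac12-\beta+o(1))\,d^2-d_0^2.$$
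This is negative for $d\le d_0$ and at least $d_0^2/4$ for $d\ge2d_0$. So the envelope dominates $\max(v_+,v_-)$ everywhere, and the family is coherent.

The initial patches have $\eta,G\ge\lambda^{-\varepsilon}$ and $\lambda^{1/2}\le\tau\le\lambda$. Since $1+52t+50\gamma<2$, they satisfy
$$\sum|Q|\le C,\qquad\sum|Q|\,(W_1+\eta^{-\gamma})\le C\lambda^{2\alpha}.\tag{3.6}$$

**The rule.** Call a patch *terminal* if at least one of the following holds:

- (T1) $\eta<\lambda^{-\varepsilon}$;
- (T2) $G<\lambda^{-\varepsilon}$;
- (T3) $\tau<\lambda^{t/2}$ and $r>\lambda^{-1-t/4}$;
- (T4) $\tau<\lambda^{t/4}$.

A nonterminal patch is flooded if $\tau<\lambda^{t/2}$ and $\eta\ge\eta_1$. Otherwise it is corrugated. A nonterminal patch with $\tau<\lambda^{t/2}$ has
$$r\le\lambda^{-1-t/4},\qquad\tau\ge\lambda^{t/4},\qquad G\ge\lambda^{t/2},\tag{3.7}$$
so Lemma 3.2 applies whenever it is needed.

Each step at least halves $\tau$. So after at most $\log_2\lambda$ generations all patches are terminal. Each step multiplies $G$ by at most a dimensional constant, so $G\le\lambda^B$ throughout. Parts (b) and (c) now follow from the two lemmas, since every parent is nonterminal and $r=\tau/(\lambda G)$. Part (d) is inherited from the initial family.

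For (e), coherence implies that near any point $x$, the envelope is the maximum of the functions of the cells containing $x$. These functions have gradient at most $\lambda^B$.

**Volume of the terminal patches.** Neither operation increases the total volume $\sum|Q|$ of the patches.

*Type (T1).* By Lemma 3.3(c) and (3.6), the sum of $|Q|\eta^{-\gamma}$ over all generations is at most $C\lambda^{2\alpha}\log^2\lambda$. So these patches have total volume at most
$$C\lambda^{2\alpha-\gamma\varepsilon}\log^2\lambda=C\lambda^{-2\alpha}\log^2\lambda.$$

*Types (T2) and (T3).* Follow each line of descent until a patch first is terminal or has $\tau<\lambda^{t/2}$. Let $\mathcal A$ be the set of patches reached. Only corrugations have occurred so far, so Lemma 3.3(a) gives $\sum_{\mathcal A}|Q|W_1\le C\lambda^{2\alpha}$. By (3.7), no later patch is of type (T2) or (T3).

In case (T2) we have $W_1\ge\lambda^\varepsilon$. In case (T3),
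$$W_1\ge\lambda r^{1-t}/\tau\ge\lambda^{1-(1-t)(1+t/4)-t/2}\ge\lambda^{t/4}\ge\lambda^\varepsilon.$$
So these patches have total volume at most $C\lambda^{2\alpha-\varepsilon}$.

*Type (T4).* Every member of $\mathcal A$ has $\tau\ge\lambda^{t/2-32\varepsilon}$ and $\eta\ge\lambda^{-32\varepsilon}$. Hence it has $W_2\le\lambda^{-t^2/2+\varepsilon}$. Lemma 3.3(b) applies to all later steps, and a patch of type (T4) has $W_2\ge\lambda^{-t^2/4}$. So these patches have total volume at most $C\lambda^{-t^2/4+\varepsilon}$.

Finally, the double of the core has volume $O(d_0^{n-1})=O(\lambda^{-2\alpha})$. Adding these bounds proves (a). ∎

## 4. An approximate eigenfunction

Fix the family of Proposition 3.4 and a large integer $K$. Constants, and the lower threshold for $\lambda$, may now depend on $K$. **The exponents $B$ do not depend on $K$.** Write $J\phi=e^{-\lambda v}(\phi,\nabla\phi)$.

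**Lemma 4.1.** Let $x_0\in M$, and let $(Q,f)$ be a cell with $x_0\in Q$ and $f(x_0)=v(x_0)$. There are real smooth functions $\phi_0,\dots,\phi_n$, supported in $2Q$, such that on $M$
$$|\nabla^j\phi_i|\le\lambda^{B(j+1)}e^{\lambda v},\qquad|\nabla^j(\Delta+\lambda^2)\phi_i|\le\lambda^{-K}e^{\lambda v}\qquad(j\le K),\tag{4.1}$$
and
$$|\det(J\phi_0,\dots,J\phi_n)(x_0)|\ge\lambda^{-B}.\tag{4.2}$$
For a lake they are nonnegative. For the core they are chosen from a fixed list of $2n$ functions.

*Proof.* **A lake.** Use affine coordinates $y$ in which $2Q=\{|y|\le\frac12\}$. The radius is $o(1/\lambda)$, so the rescaled operator $\Delta+\lambda^2$ converges smoothly to the Euclidean Laplacian. Solve its Dirichlet problem in $\{|y|<1\}$ with boundary data $2,\ 2+y_1,\dots,2+y_n$. The solutions converge smoothly to these affine functions, so they are positive and have independent $1$-jets.

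Multiply them by $e^{\lambda f}$ and by a nonnegative cutoff that equals $1$ on $Q$ and is supported in $2Q$. Errors occur only on $2Q\setminus Q$, where $e^{\lambda f}\le e^{-\log^2\lambda}e^{\lambda v}$ by (3.2). This gives (4.1) and (4.2).

**The core.** For large $\lambda$ the metric is round on $2Q$. The real and imaginary parts of $z^m$ and $z^{m-1}x'_i$, for $1\le i\le n-1$, are exact solutions there. Multiply them by $e^{\lambda d_0^2}$ and by a cutoff as above. Since $e^{\lambda f}=e^{\lambda d_0^2}|z|^m$, estimate (4.1) follows from (3.2).

Suppose first that $\theta(x_0)=0$. The functions $x_i'/|z|$ are coordinates on $\{\theta=0\}$. The function $\operatorname{Im}z^m$ vanishes on that set and has $\theta$-derivative $m|z|^m$. So the $1$-jets of $\operatorname{Re}z^m$, $\operatorname{Im}z^m$ and $\operatorname{Re}(z^{m-1}x_i')$ have determinant comparable to $m|z|^{m(n+1)}$. For general $x_0$, rotation in $\theta$ and multilinearity give (4.2) for some $n+1$ of the $2n$ functions.

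**A patch.** Put
$$G_0=|\nabla f(x_0)|,\qquad\Lambda=\lambda r\sqrt{1+G_0^2},\qquad q=G_0/\sqrt{1+G_0^2}.$$
Then $\Lambda\ge\frac12\lambda^{t/5}$ and $q\ge c\lambda^{-2\varepsilon}$. Use the coordinates $x=\exp_{x_0}(ry)$ and the metric $r^{-2}g=\delta_{ij}+O(|y|^2)$, all of whose derivatives are bounded uniformly in $\lambda$. After multiplication by $r^2$, the operator becomes $\Delta+\Lambda^2(1-q^2)$.

By (3.1),
$$\lambda(f(x)-f(x_0))=\Lambda\big(p\cdot y+\tfrac12H(y,y)+O(|y|^3)\big),\qquad|p|=q,\quad|H|\le Cq.$$
Also by (3.1), there is a unit vector $e\perp p$ with
$$s:=\frac{H(e,e)+H(p,p)}{1+q^2}\ge cq\eta^{11/10}\ge\lambda^{-40\varepsilon}\ge\Lambda^{-1/10}.$$

*The phase.* Let $A=H-s\,\mathrm{Id}$, so that $A(p,p)+A(e,e)=0$. This is exactly the compatibility condition for the existence of a real symmetric matrix $A'$ with
$$A'e=Ap,\qquad A'p=-Ae.$$
Since $|A|\le Cq$, we can take $|A'|\le C$. The vector $\zeta=p+ie$ satisfies $\zeta\cdot\zeta=q^2-1$ and $(A+iA')\zeta=0$.

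For any $L$ we can now find a polynomial
$$\Theta=\zeta\cdot y+\tfrac12(A+iA')(y,y)+\Theta_3+\dots+\Theta_L,$$
with bounded coefficients and $\Theta_j$ homogeneous of degree $j$, such that
$$\langle\nabla\Theta,\nabla\Theta\rangle+1-q^2=O(|y|^L).$$
Here the pairing is complex bilinear. The terms of degrees $0$ and $1$ vanish by the choice of $\zeta$ and $A'$. In degree $j\ge2$, the equation prescribes $\zeta\cdot\partial\Theta_{j+1}$ in terms of earlier coefficients. It is solvable with uniform bounds, because $1\le|\zeta|\le2$ and so $\zeta\cdot\partial$ has a bounded right inverse on homogeneous polynomials of each degree.

*The amplitudes.* In the same way, find polynomials $a_0,\dots,a_L$ with bounded coefficients such that
$$2\langle\nabla\Theta,\nabla a_k\rangle+a_k\Delta\Theta+\Delta a_{k-1}=O(|y|^L),$$
where $a_{-1}=0$ and $a_k(0)=0$ for $k\ge1$. We may start with $a_0=1+O(|y|)$. We may also start with $a_0=\xi^*\cdot y+O(|y|^2)$, for any bounded $\xi^*$ with $\zeta\cdot\xi^*=0$. We use the first choice once, and the second with
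$$\xi^*=q\xi+i\big(q(p\cdot\xi)e-(e\cdot\xi)p/q\big),$$
as $\xi$ runs through an orthonormal basis of $\mathbb R^n$.

For each of these $n+1$ choices, set
$$\phi=e^{\lambda f(x_0)}\chi(\Lambda^{2/5}y)\operatorname{Re}\Big(e^{\Lambda\Theta}\sum_{k\le L}\Lambda^{-k}a_k\Big),$$
where $\chi$ is supported in the unit ball and equals $1$ on the ball of radius $\frac12$. The support of $\phi$ lies in $2Q$. On it $\Lambda|y|^3\le1$, so
$$\big|e^{\lambda f(x_0)+\Lambda\Theta}\big|\le Ce^{\lambda f-\Lambda s|y|^2/2}\le Ce^{\lambda v-\Lambda s|y|^2/2}.$$

Errors from the cutoff therefore carry a factor $\exp(-\Lambda^{1/10}/8)$. The other errors are at most $Cr^{-2}\Lambda^{2-2L/5}e^{\lambda v}$. Each $x$-derivative costs a factor of at most $C\Lambda/r\le\lambda^B$. So (4.1) holds if $L$ is large in terms of $K$.

At $y=0$, the $1$-jets of $e^{-\lambda f(x_0)}\phi$ in the variable $y$ are $(1,*)$ and $(0,\,q\xi+O(\Lambda^{-1}))$. Since $q\Lambda\to\infty$, this gives (4.2). ∎

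**Proposition 4.2.** There is a real $u\in C^\infty(M)$ with the following properties.

(a) For $j\le K$, $\ |\nabla^ju|\le\lambda^{B(j+1)}e^{\lambda v}$ and $|\nabla^j(\Delta+\lambda^2)u|\le\lambda^{B-K}e^{\lambda v}$.

(b) $|Ju|\ge\lambda^{-B}$ on $M$.

(c) $u>0$ on $M\setminus X$.

(d) On $\{d\le d_0/2\}$, $u$ is an exact solution of the form
$$u=e^{\lambda d_0^2}\operatorname{Re}\big[z^m(\zeta_0+\zeta'\cdot x'/z)\big],$$
with complex constants satisfying $1\le|\zeta_0|\le C$ and $|\zeta'|\le C$.

*Proof.* By (4.1) and Proposition 3.4(e), the jets $J\phi_i$ are $\lambda^B$-Lipschitz. So, after increasing $B$, estimate (4.2) persists on a ball of radius $\lambda^{-B}$ about $x_0$. Cover $M$ by polynomially many such balls and list the corresponding functions. List each of the $2n$ core functions exactly once.

Let $u=\sum c_i\phi_i$, where the $c_i$ are independent and uniform on $[1,2]$. Then (a) and (d) hold for every outcome.

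Fix $x$, and condition on all coefficients except $n+1$ whose jets satisfy (4.2) at $x$. For some $B_1=B_1(n)$ we obtain
$$\mathbb P(|Ju(x)|\le s)\le\lambda^{B_1}s^{n+1}\qquad(s>0).$$
We may also assume that $|Ju|$ is $\lambda^{B_1}$-Lipschitz for every outcome. Take a net of mesh $s\lambda^{-B_1}/2$ with at most $C(\lambda^{B_1}/s)^n$ points. The probability that $|Ju|\le s$ somewhere on the net is at most $C\lambda^{(n+1)B_1}s$. This is less than $1$ for $s=\lambda^{-(n+1)B_1-1}$. So some outcome has $|Ju|\ge s/2$ on all of $M$, which is (b).

On the open set $M\setminus X$ only lake functions contribute, so $u\ge0$ there. A zero would be a critical point, contrary to (b). This proves (c). ∎

By (d), on $\{d\le d_0/2\}$ we can write $u=\operatorname{Re}e^\Psi$, where $\theta$ is lifted to $\mathbb R$ and
$$|e^\Psi|\asymp e^{\lambda v}=e^{\lambda d_0^2}\cos^md,\qquad\nabla\Psi=m(-\tan d\,\nabla d+i\nabla\theta)+O(1).\tag{4.3}$$

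## 5. An exact eigenfunction

For an eigenfunction $w$ with eigenvalue $\lambda^2$, put
$$\Omega(w)=\{x:\ w(x)>0,\ \operatorname{dist}(x,\{w<0\})<\lambda^{-1-\alpha}\}.$$
Call $w$ *unbalanced* if its eigenvalue is simple, $0$ is a regular value of $w$, and
$$\operatorname{vol}(M\setminus\Omega(w))<\lambda^{-\alpha/2}.\tag{5.1}$$
Every compact subset of $\Omega(w)$ stays in $\Omega$ under small $C^0$ changes of $g$, $\lambda$ and $w$. So (5.1) is stable under such changes.

**Proposition 5.1.** Every $C^\infty$ neighbourhood of a metric $g\in\mathcal G$ contains metrics in $\mathcal G$ that have unbalanced eigenfunctions with arbitrarily large $\lambda$.

*Proof.* Take $u$ from Proposition 4.2. Call a quantity *negligible* if, for any given $k$ and $N$, its $C^k$ norm is $O(\lambda^{-N})$ once $K$ is chosen large enough. This notion is usable because $B$ does not depend on $K$.

**Step 1: a weighted equation.** Put
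$$h=-\frac{(\Delta+\lambda^2)u}{u^2+|\nabla u|^2},\qquad a=1+hu,\qquad b=1+\lambda^{-2}\big(hu-\operatorname{div}(h\nabla u)\big).$$
Since $\operatorname{div}(hu\nabla u)=h|\nabla u|^2+u\operatorname{div}(h\nabla u)$, we get
$$\operatorname{div}(a\nabla u)+\lambda^2bu=0.$$
The functions $a-1$ and $b-1$ vanish on $\{d<d_0/2\}$. They are negligible by Proposition 4.2(a),(b), because the factors $e^{\lambda v}$ cancel.

**Step 2: matching the two weights.** We solve
$$\lambda^{-2}\operatorname{div}(a\nabla\varphi)+b\varphi=a^{\frac n{n-2}}\varphi^{\frac{n+2}{n-2}}.$$
The minimum and maximum of $(b\,a^{-n/(n-2)})^{(n-2)/4}$ are a constant subsolution and a constant supersolution. So there is a smooth solution $\varphi$ between them. The $W^{2,p}$ and Schauder estimates lose only a fixed power of $\lambda$ per derivative, so $\varphi-1$ is negligible.

Let $\tilde\varphi=1+\chi(d/d_0)(\varphi-1)$, where $\chi=0$ on $[0,\frac17]$ and $\chi=1$ on $[\frac15,\infty)$. Put
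$$w=u/\tilde\varphi,\qquad\tilde a=a\tilde\varphi^2,\qquad\tilde b=b\tilde\varphi^2+\lambda^{-2}\tilde\varphi\operatorname{div}(a\nabla\tilde\varphi).$$
The product rule gives
$$\operatorname{div}(\tilde a\nabla w)+\lambda^2\tilde bw=0.$$
The functions $\tilde a-1$ and $\tilde b-1$ are negligible and vanish for $d\le d_0/7$. Outside the shell $\{d_0/7\le d\le d_0/5\}$ we have $\tilde b=\tilde a^{n/(n-2)}$.

**Step 3: the metric.** Define positive functions $s_1,s_2$ by $s_1^2=\tilde b/\tilde a$ and $s_1s_2^{n-1}=\tilde b$. Outside the shell, $s_1=s_2$.

On $\{d_0/8\le d\le d_0/4\}$, formula (4.3) gives $|\nabla u|\ge c\,md_0\,e^{\lambda v}$, and hence $|\nabla w|\ge e^{\lambda v}$. So the unit covector $\nu$ dual to $\nabla w/|\nabla w|$ is smooth there. Its derivatives are bounded by powers of $\lambda$ that do not depend on $K$. Set
$$g'=s_2^2\,g+(s_1^2-s_2^2)\,\nu\otimes\nu,$$
with the second term extended by zero.

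This is a smooth metric, $g'-g$ is negligible, and $g'=g$ near $\Gamma$. By (2.3), $g'\in\mathcal G$. Its volume form is $\tilde b$ times that of $g$, and $\nabla_{g'}w=s_1^{-2}\nabla w$. Hence
$$\Delta_{g'}w=\tilde b^{-1}\operatorname{div}(\tilde a\nabla w)=-\lambda^2w.$$

**Step 4: the estimate (5.1).** We have $\lambda^{-B}\le|Jw|\le\lambda^B$, so $0$ is a regular value of $w$.

Let $x\notin X$. Then $w(x)>0$, and the envelope at $x$ is attained by a lake. By (3.2) and Proposition 3.4(c), there is a point $x_1$ within $C\lambda^{-1-t/4}$ of $x$ with
$$\lambda v(x_1)\ge\lambda v(x)+\log^2\lambda.$$
Suppose that $w\ge0$ on $B_{g'}(x,\lambda^{-1-\alpha})$. Since $\alpha<t/4$, Harnack's inequality and the gradient estimate give
$$\lambda^{-B}e^{\lambda v(x_1)}\le|w(x_1)|+|\nabla w(x_1)|\le C\lambda^2w(x)\le C\lambda^{B+2}e^{\lambda v(x)}.$$
This is impossible for large $\lambda$. So $M\setminus X\subset\Omega(w)$, and (5.1) follows from Proposition 3.4(a).

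**Step 5: simplicity.** We now work in the metric $g'$. On $\{d<d_0/8\}$ we have $g'=g$ and $w=\operatorname{Re}e^\Psi$. By (4.3), the set $\{\operatorname{Im}\Psi=\pi/2\}$ is a connected graph over a disc in the variable $x'$. On this graph $w=0$ and $|\nabla w|\asymp me^{\lambda d_0^2}\cos^md$. Since $md_0^2\to\infty$, the function $|\nabla w|$ is not constant on it. Hence there is a small ball $O$, with closure disjoint from $\Gamma$, on which $w$ and $|\nabla w|^2$ have independent differentials.

Let $\phi$ be an eigenfunction with the same eigenvalue that is not a multiple of $w$. Let $\Pi$ be the orthogonal projection onto $(\nabla w)^\perp$, and put $Y=\Pi\nabla\phi$.

We claim that $Y\not\equiv0$ on $O$. Otherwise $\phi=\Xi(w)$ locally, and
$$\Xi''(w)|\nabla w|^2=\lambda^2\big(w\,\Xi'(w)-\Xi(w)\big).$$
Independence forces both sides to vanish, so $\phi$ is a multiple of $w$ on an open set. By unique continuation it is a multiple of $w$ on $M$, a contradiction.

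Choose $0\le\chi\in C_c^\infty(O)$ with $\chi Y\not\equiv0$, and set
$$A=\chi\Big(Y\otimes Y-\frac{|Y|^2}{n-1}\Pi\Big),\qquad g_s=g'(e^{-sA}\cdot,\cdot).$$
The endomorphism $A$ is symmetric and trace-free, and $A\nabla w=0$. So $g_s$ has the same volume form as $g'$, and $w$ has the same gradient. Thus $w$ remains an eigenfunction with eigenvalue $\lambda^2$ for all $s$.

By analytic perturbation theory [K, Ch. VII], the derivatives of the eigenvalue branches through $\lambda^2$ are the eigenvalues of the form $\int\langle A\nabla\cdot,\nabla\cdot\rangle$ on the eigenspace. This form is nonzero, since
$$\int\langle A\nabla\phi,\nabla\phi\rangle=\frac{n-2}{n-1}\int\chi|Y|^4>0.$$
So the multiplicity of $\lambda^2$ drops for small $s\ne0$.

The functions $w$ and $|\nabla w|^2$ are unchanged, so the argument can be repeated. Finitely many arbitrarily small perturbations make $\lambda^2$ simple. They preserve (5.1) and membership in $\mathcal G$. ∎

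## 6. Proofs of the theorems

Let $\overline{\mathcal G}$ be the closure of $\mathcal G$ in the space of smooth metrics. It is a Baire space. Let $\mathcal O_j$ be the set of metrics in $\overline{\mathcal G}$ that have an unbalanced eigenfunction with $\lambda>j$.

A simple eigenvalue depends continuously on the metric, and so does its normalized eigenfunction in $C^1$. Hence $\mathcal O_j$ is open in $\overline{\mathcal G}$. It is dense by Proposition 5.1. So $\bigcap_j\mathcal O_j$ is residual in $\overline{\mathcal G}$. On $S^n$ it contains metrics arbitrarily close to the round one, by Lemma 2.1.

**Proof of Theorem 1.** Fix a metric in this intersection, and let $u$ be an unbalanced eigenfunction with $\lambda$ large. We show that $\delta=\alpha/(5n)$ works. Part 1 follows at once from (5.1).

*Part 2.* Put $\rho=\lambda^{-1-\alpha}$ and $Z=\{u=0\}$. Apply Theorem L to the harmonic function $e^{\lambda s}u(x)$ on $M\times\mathbb R$, whose zero set is $Z\times\mathbb R$. This gives
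$$\mathcal H^{n-1}(Z\cap B(x,\rho))\ge c\rho^{n-1}\qquad(x\in Z).$$
The $\rho$-neighbourhood of $Z$ contains $\Omega(u)$, so it has at least half the volume of $M$. Hence there are at least $c\rho^{-n}$ disjoint balls of radius $\rho$ centred on $Z$. Summing gives $\mathcal H^{n-1}(Z)\ge c\lambda^{1+\alpha}$.

*Part 3.* Now put $\rho=R/\lambda$ and $\kappa=\lambda^{-\alpha/4}$. Constants may depend on $R$. By (5.1), Fubini's theorem and Chebyshev's inequality, all $x$ outside a set of volume $C\kappa$ satisfy
$$x\in\Omega(u),\qquad\operatorname{vol}(\{u<0\}\cap B(x,2\rho))\le\kappa\rho^n.$$
Fix such an $x$, and let $\mu(s)=\sup_{B(x,s\rho)}\max(-u,0)$. The function $\max(-u,0)$ is a subsolution of $\Delta+\lambda^2$. The local maximum principle on balls of radius $l\rho$ gives
$$\mu(s)\le C\kappa\,l^{-n}\mu(s+l)\qquad(s+l\le2).$$
Taking $l=(2C\kappa)^{1/n}$ and iterating, we get $\mu(2)\ge2^{c\kappa^{-1/n}}\mu(3/2)$.

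The function $u+\mu(3/2)$ is nonnegative on $B(x,\frac32\rho)$ and solves $(\Delta+\lambda^2)(u+\mu(3/2))=\lambda^2\mu(3/2)$. Also $u$ has a zero in $B(x,\rho)$, because $x\in\Omega(u)$. The inhomogeneous Harnack inequality gives $\sup_{B(x,\rho)}|u|\le C\mu(3/2)$. Hence
$$\mathcal N_u(B(x,\rho))\ge c\lambda^{\alpha/(4n)}-C\ge\lambda^\delta.\qquad∎$$

**Proof of Theorem 2.** Let $E$ be a finite union of coordinate cubes. In the proof of Proposition 4.2, change the sign of every function that comes from a lake centred outside $E$. Parts (a), (b) and (d) are unaffected. Outside $X$ and the closed $1/\lambda$-neighbourhood of $\partial E$, the function $u$ is now positive on $E$ and negative off $E$.

Steps 1–3 and 5 of Proposition 5.1 use only (a), (b) and (d), and they preserve the sign of $u$. Consider the metrics in $\overline{\mathcal G}$ that have a simple eigenvalue whose eigenfunction $w$ has $0$ as a regular value and satisfies $\operatorname{vol}(\{w>0\}\triangle E)<1/j$. They form a dense set by this construction, and an open set as before.

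Intersect these sets over all $j$ and over a countable collection of such $E$ that is dense in measure. Then intersect with $\bigcap_j\mathcal O_j$. The result is residual in $\overline{\mathcal G}$, and every metric in it satisfies both theorems. ∎
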